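\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\p}{\partial}

\title[Vanishing dissipation limit to curved rarefaction waves]{Vanishing dissipation limit to curved rarefaction waves for the multi-dimensional compressible Navier-Stokes-Fourier equations}
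\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vanishing dissipation limit is justified for centered rarefaction waves of the compressible Euler equations that issue from a curved surface, in any dimension $d\ge2$ and without symmetry. The Euler flow may contain two fans of arbitrary strength, weak discontinuities, vorticity and variable entropy. For every $\alpha<1/2$, classical solutions of the Navier-Stokes-Fourier equations are constructed on a time interval independent of the dissipation $\eps$, and they converge uniformly at the rate $\eps^\alpha$ away from the initial time. No exponent larger than $1/2$ is possible. In the proof, the corners of the wave are rounded along hyperbolas, and the dissipation is recovered by a sequence of multi-dimensional hyperbolic waves.
\end{abstract}

\maketitle

\section{Introduction}

A viscous, heat-conducting gas is governed by the compressible Navier-Stokes-Fourier equations
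\begin{equation}\label{NS}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=\eps\dv\mathbb S,\\
\big(\rho(e+\frac12|u|^2)\big)_t+\dv\big(\rho(e+\frac12|u|^2)u+pu\big)=\eps\dv(\mathbb Su+\kappa\nabla\theta),
\end{cases}
\end{equation}
whose limit as $\eps\to0+$ is the subject of this paper. Here $\rho>0$, $u\in\R^d$ and $\theta>0$ are the density, velocity and temperature, and $x=(x_1,y)\in\Omega=\R\times\T^{d-1}$ with $\T=\R/\mathbb Z$ and $d\ge2$. The viscous stress is $\mathbb S=\mu(\nabla u+\nabla u^\top)+\mu'(\dv u)I$, and the constants satisfy
\[
\mu>0,\qquad 2\mu+d\mu'\ge0,\qquad\kappa>0.
\]
The pressure $p$, internal energy $e$ and entropy $\mathsf s$ are smooth functions of $(\rho,\theta)$ with $\theta\,d\mathsf s=de-p\rho^{-2}d\rho$, $p_\rho>0$ and $e_\theta>0$. All statements and proofs also cover the barotropic Navier-Stokes equations: one deletes $\theta$ and the last equation, and puts $p_\theta=0$.

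For $U=(\rho,u,\theta)$ we write \eqref{NS} as $\cN(U):=\cE(U)-\eps\mathcal V(U)=0$, where
\[
\cE(U)=U_t+\sum_{j}A_j(U)\p_jU,\qquad
\mathcal V(U)=\sum_{j,l}B_{jl}(U)\p_j\p_lU+Q(U,\nabla u).
\]
With $S=\operatorname{diag}(p_\rho/\rho,\rho I,\rho e_\theta/\theta)$, the matrices $SA_j$ are symmetric, $SQ=(0,0,\theta^{-1}\mathbb S:\nabla u)$, and
\begin{equation}\label{visc}
S\sum B_{jl}\p_j\p_lU=\big(0,\ \mu\Delta u+(\mu+\mu')\nabla\dv u,\ \kappa\theta^{-1}\Delta\theta\big).
\end{equation}
The formal limit is the Euler system $\cE(U)=0$.

An expansive jump of the Euler data across a surface is resolved by centered rarefaction waves. Their construction in several dimensions was posed as a problem by Majda \cite{Ma}. It was carried out by Harabetian \cite{Ha} for piecewise analytic data, and by Alinhac \cite{Al} for a single fan with compatible data. Luo and Yu \cite{LY1,LY2} treated two fans in two-dimensional irrotational isentropic flow, and Jia and Luo \cite{JL} allowed vorticity. We ask whether such waves are limits of classical solutions of \eqref{NS}.

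In one dimension much is known. For artificial viscosity we refer to Goodman and Xin \cite{GX} and Bianchini and Bressan \cite{BB}. For the isentropic Navier-Stokes equations, Xin \cite{Xi} proved the limit to a centered rarefaction wave with the rate $\eps^{1/4}|\ln\eps|$. Heat-conducting gases were treated in \cite{JNS,XZ}. Huang, Wang and Yang \cite{HWY} handled the superposition of a rarefaction wave and a shock by adding to the profile a \emph{hyperbolic wave}. This is a solution of the linearized Euler equations whose source is the viscous error of the inviscid profile.

In several dimensions, Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} justified the limit to curved shocks under a spectral stability condition. Recent results on planar shocks and on entropy waves are in \cite{CCVW,FLV}. For rarefaction waves, Li, Wang and Wang \cite{LWW1} used a hyperbolic wave to prove the limit to a planar wave for the two-dimensional isentropic system, with the rate $\eps^{1/6}|\ln\eps|$. They then treated the three-dimensional system \eqref{NS} for an ideal gas, with the rate $\eps^{1/6}|\ln\eps|^2$ \cite{LWW2}. See \cite{HLWX} for planar waves with vacuum and \cite{WWZ} for the Boltzmann equation. In all these results on rarefaction waves the limit is a function of $x_1/t$. The relative entropy method gives $L^2$ stability of rarefaction waves \cite{FKV,LY2}, but it provides neither a uniform lifespan for classical viscous solutions nor uniform convergence. To our knowledge, the counterpart of \cite{GMWZ} for curved rarefaction waves has been open.

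We now describe the waves. For $q=(q_2,\dots,q_d)$ let $\mathbf n=(1,-q)$ and $A(U,q)=\sum n_jA_j(U)$. The eigenvalues of $A$ are
\[
\lambda_i(U,q)=u\cdot\mathbf n+i\,|\mathbf n|\Big(p_\rho+\frac{\theta p_\theta^2}{\rho^2e_\theta}\Big)^{1/2},\qquad i=-1,0,1.
\]
The eigenvalues $\lambda_{\pm1}$ are simple, and their eigenvectors $\mathbf r_{\pm1}$ have a nonzero velocity component. There is a smooth matrix $R(U,q)$ of eigenvectors with $R^\top SR=I$, and we take $\mathbf r_{\pm1}$ to be columns of $R$.

\begin{definition}\label{def}
A \emph{centered rarefaction wave} on $[0,T_*]$, issuing from $\{x_1=\phi(y)\}$, is a continuous function $U^r$ on $(0,T_*]\times\Omega$ with the following properties. It takes values in a compact subset of $\{\rho,\theta>0\}$ and equals constant states for $\pm x_1$ large. Moreover:
\begin{enumerate}
\item There are fronts $\varphi_1,\dots,\varphi_K\in C^\infty([0,T_*]\times\T^{d-1})$ with $\varphi_k(0,\cdot)=\phi$, $\varphi_{k+1}-\varphi_k\ge ct$ for some $c>0$, and
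\[
\p_t\varphi_k=\lambda_{i(k)}(U^r,\nabla_y\varphi_k)\quad\text{on }x_1=\varphi_k.
\]
The type $i(k)$ is nondecreasing in $k$. It takes the value $0$ once, and each of the values $\pm1$ once or twice.
\item $U^r$ solves the Euler system off the fronts. It is smooth up to the boundary, including $t=0$, in $\{x_1\le\varphi_1\}$ and in $\{x_1\ge\varphi_K\}$. For $1\le k<K$ the function
\[
V^k(t,s,y)=U^r\big(t,(1-s)\varphi_k+s\varphi_{k+1},y\big)
\]
extends smoothly to $[0,T_*]\times[0,1]\times\T^{d-1}$.
\item If $i(k)=i(k+1)$, then $\p_sV^k|_{t=0}$ vanishes nowhere, and the sector between the two fronts is called a \emph{fan} of type $i(k)$. Otherwise $\p_sV^k|_{t=0}=0$.
\end{enumerate}
\end{definition}

The gradient of $U^r$ may jump across any front. A front which does not bound a fan need not carry a singularity. Thus, for a single fan between two smooth flows, the two remaining fronts are just characteristic surfaces of the adjacent smooth flow, and they always exist for a short time. Smoothness in the blown-up variable $s$ is the notion of regularity used in \cite{Al}.

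Initial perturbations will be measured in the scaled norm
\[
\|f\|_{m,\eps}^2=\eps^{-d}\sum_{|\beta|\le m}\|(\eps\p_x)^\beta f\|_{L^2(\Omega)}^2.
\]
Our main results are the following.

\begin{theorem}\label{thm1}
Let $U^r$ be a centered rarefaction wave on $[0,T_*]$. Let $0<T<T_*$, $0<\alpha<\frac12$, and let $m>\frac d2+2$ be an integer. Then there are positive constants $\eps_0,c_0,C$ and smooth functions $U_0^\eps$, $0<\eps<\eps_0$, with the following property. If $\|\Phi_0\|_{m,\eps}\le c_0$, then \eqref{NS} with the initial value $U_0^\eps+\Phi_0$ has a unique classical solution $U^\eps\in U_0^\eps+C([0,T];H^m(\Omega))$, and for $0\le t\le T$,
\begin{align}
\|U^\eps(t)-U^r(t)\|_{L^\infty(\Omega)}&\le\frac{C\eps^\alpha}{t+\eps^\alpha}+C\|\Phi_0\|_{m,\eps},\label{rate}\\
\|U^\eps(t)-U^r(t)\|_{L^2(\Omega)}&\le C\eps^{\alpha/2}.\label{rate2}
\end{align}
If $\Phi_0=0$, then also $\|\nabla U^\eps(t)\|_{L^\infty(\Omega)}\le C/(t+\eps^\alpha)$.
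\end{theorem}

\begin{theorem}\label{thm2}
Suppose that $U^r$ contains a fan. For every sufficiently small $t_0>0$ there are $c,\eps_1>0$ such that, for $\eps<\eps_1$, every classical solution $U^\eps$ of \eqref{NS} on $[t_0,2t_0]\times\Omega$ satisfies
\[
\sup_{[t_0,2t_0]\times\Omega}|U^\eps-U^r|\ge c\,\eps^{1/2}.
\]
\end{theorem}

No smallness of the strength, of the curvature or of $T_*$ is assumed. Even for planar waves, \eqref{rate} improves the rates quoted above. As for shocks in \cite{GX,GMWZ}, the Euler solution is given and the viscous data are prepared. These data converge to the discontinuous Euler data by \eqref{rate2}. We do not treat discontinuous data for \eqref{NS}, nor the endpoint $\alpha=\frac12$. The proof uses only finitely many derivatives of the functions in Definition \ref{def}, the number depending on $d$, $m$ and $\alpha$.

The proof builds on the idea of \cite{LWW1}. There the dissipation is recovered by a hyperbolic wave, which is estimated with a large power of the density as a weight, and the remainder is controlled in the variables $(t/\eps,x/\eps)$. For a curved wave, Burgers' equation no longer gives a smooth exact Euler solution. Also, the hyperbolic wave solves a multi-dimensional system with coefficients of size $1/t$, which does not decouple. We deal with this in three steps.

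First, each corner of $U^r$ is rounded along a hyperbola which is transported by the characteristics. The error is then small in the characteristic component. Second, we prove weighted conormal estimates for the linearized Euler system which lose only an arbitrarily small power of $\eps$. This is possible because the singular commutators are triangular and their diagonal has a good sign. Third, the part of the source concentrated at the edges of the fans, which is too large for the $L^2$ estimate, is removed by explicit integration. The hyperbolic wave can then be iterated to any order. Conormal estimates for rarefaction waves go back to \cite{Al}; for thin internal waves see \cite{GR}. The use of approximate solutions of high order follows \cite{GX,GMWZ}.

Section 2 constructs the solution profile. Section 3 reduces Theorem \ref{thm1} to an a priori estimate, which is proved in Section 4. Section 5 proves Theorem \ref{thm2}.

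Throughout, $C$ and $c$ are positive constants independent of $\eps$, which may depend on $U^r$, $T$, $\alpha$ and $m$. We write $\langle s\rangle=(1+s^2)^{1/2}$, and $\eps$ is always sufficiently small.

\section{Construction of the Solution Profile}

We use the parameters
\begin{equation}\label{par}
\delta=\eps^\alpha,\qquad\gamma=\eps^{(1-2\alpha)/5},\qquad\nu=\eps/\gamma=\gamma^4\delta^2.
\end{equation}
The profile is built for $\delta/4\le t\le T_*$, so that $\nu\ll t^2$. The viscous solution will start from its value at $t=\delta$.

\subsection{Smooth Approximate Rarefaction Wave}

For a change of variables $x_1=\Psi(t,s,y)$, set $V=U(t,\Psi,y)$ and $J=\Psi_s/t$. Then
\begin{equation}\label{chg}
t\cE(U)=tV_t+t\sum_{j\ge2}A_j(V)\p_{y_j}V+J^{-1}\big(A(V,\nabla_y\Psi)-\Psi_t\big)V_s.
\end{equation}
We shall place the $k$th front at $s=k$. The points $1,\dots,K$ divide $\R$ into closed intervals, and those corresponding to fans are also called fans. A function of $(t,s,y)$ is \emph{piecewise smooth} if it is continuous, and smooth for $0\le t\le T_*$ and $s$ in each of these intervals.

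Near $s=k$ we write $z=s-k$. Put $\iota^\pm=0$ if the side $\pm z>0$ is a fan, and $\iota^\pm=1$ otherwise. Then $\ell=\iota^++\iota^-$ equals $1$ at an edge of a fan and $2$ at any other front. Let $D_0=t\p_t-\iota^\pm z\p_s$ for $\pm z\ge0$.

\begin{lemma}\label{coord}
There is a piecewise smooth function $\Psi=\phi(y)+t\sigma(s,y)+t^2\psi(t,s,y)$, with $\Psi(t,k,y)=\varphi_k$ and $J\ge c$, such that:

(1) $\sigma$ is smooth, $\sigma_s=1$ near each $s=k$, and $J=1$ for $s\notin[0,K+1]$.

(2) $V=U^r(t,\Psi,y)$ is piecewise smooth. For $V_0=V|_{t=0}$ we have $\p_sV_0=0$ outside the fans. In a fan of type $i$,
\begin{equation}\label{fan}
\lambda_i(V_0,\nabla\phi)=\sigma,\qquad\p_sV_0\parallel\mathbf r_i(V_0,\nabla\phi).
\end{equation}

(3) On both sides of $s=k$, $\lambda_{i(k)}(V,\nabla_y\Psi)-t^{-1}D_0\Psi=O(z^2)$.
\end{lemma}

\begin{proof}
Letting $t\to0$ in \eqref{chg} gives $(A(V_0,\nabla\phi)-\sigma)\p_sV_0=0$. This yields \eqref{fan} in any such coordinates, in particular in those of Definition \ref{def}. Differentiating \eqref{fan} in $s$, we see that in a fan $t\nabla_U\lambda_i\cdot\p_1U^r$ equals $1$ at $t=0$. In the other sectors $\p_1U^r$ is a smooth function of $(t,s,y)$ up to $t=0$.

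Hence, on the $k$th front and with $\lambda=\lambda_{i(k)}$, the linear transport problems
\[
(\p_t-\nabla_q\lambda\cdot\nabla_y)\ln J_k^\pm=\nabla_U\lambda\cdot\p_1U^r\big|_{x_1=\varphi_k\pm0}-\frac{1-\iota^\pm}{t},\qquad J_k^\pm|_{t=0}=1,
\]
have smooth coefficients and sources. They define smooth positive functions $J_k^\pm(t,y)$.

Let $\zeta_k(s)$ be a cutoff equal to $1$ near $k$. On $[k,k+1]$ put
\[
J=J_k^+\zeta_k+J_{k+1}^-\zeta_{k+1}+b_k(t,y)(1-\zeta_k-\zeta_{k+1}),
\]
where $b_k$ is determined by $\int_k^{k+1}J\,ds=(\varphi_{k+1}-\varphi_k)/t$. It is smooth, and it is positive if the supports of the cutoffs are small. On the two unbounded intervals put $J=1+(J_1^--1)\zeta_1$ and $J=1+(J_K^+-1)\zeta_K$. Then $\Psi=\varphi_1+t\int_1^sJ$ satisfies (1) and (2).

The expression in (3) is $\lambda-\Psi_t+\iota^\pm zJ$. It vanishes at $z=0$, and its one-sided derivative there is
\[
tJ\,\nabla_U\lambda\cdot\p_1U^r+t\nabla_q\lambda\cdot\nabla_yJ-tJ_t-(1-\iota^\pm)J=0.\qedhere
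\]
\end{proof}

Fix a small $r\in(0,\frac18)$, independent of $\eps$, with $\sigma_s=1$ for $|s-k|\le4r$. Let $0\le\chi_k(s)\le1$ be smooth, equal to $1$ for $|s-k|\le r$ and to $0$ for $|s-k|\ge2r$. The layers and the outer region are
\[
L_k=\{|s-k|\le r\},\qquad O=\{|s-k|\ge r/2\text{ for all }k\}.
\]
At the $k$th front define $a>0>b$ by
\begin{equation}\label{hyp}
a+b=z,\qquad ab=-\omega,\qquad\omega=\nu t^{-\ell},
\end{equation}
and put $h_k=a-b=\sqrt{z^2+4\omega}$. We round a piecewise smooth function $f$ by
\[
\cR f(s)=f(s)+\sum_k\chi_k(s)\big[f(k+a)+f(k+b)-f(k)-f(s)\big],
\]
where $(t,y)$ are suppressed. In $L_k$ this is $f(k+a)+f(k+b)-f(k)$, so $\cR f$ is smooth. Note that $\cR\sigma=\sigma$. The smooth approximate rarefaction wave $\bar U$ is defined by
\[
\bar V=\cR V,\qquad\bar\Psi=\cR\Psi=\phi+t\sigma+t^2\cR\psi,\qquad\bar U(t,\bar\Psi,y)=\bar V(t,s,y).
\]
We check below that $\bar J=\bar\Psi_s/t\ge c$. From now on functions of $(t,x)$ and of $(t,s,y)$ are identified through $x_1=\bar\Psi$. Put $\bar q=\nabla_y\bar\Psi$, $\bar R=R(\bar V,\bar q)$, and
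\[
\Lambda_j=\frac{\lambda_j(\bar V,\bar q)-\bar\Psi_t}{\bar J},\qquad
\Lambda_j^0=\frac{\lambda_j(V_0,\nabla\phi)-\sigma}{\sigma_s}.
\]
For $w=\bar R^{-1}W$, let $w_j$ denote the block of components belonging to $\lambda_j$.

In the coordinates $(t,s,y)$ define
\[
h=\sum\chi_kh_k+\Big(1-\sum\chi_k\Big)\langle s\rangle,\qquad Z_0=t\p_t,\quad Z_1=h\p_s,\quad Z_j=\p_{y_j}\ \ (2\le j\le d),
\]
and $Z^\beta=Z_0^{\beta_0}\cdots Z_d^{\beta_d}$. Fix $R_0$ so large that, where $|x_1|\ge R_0$, we have $s\notin[0,K+1]$ and $\bar U$ equals the far field states. Let $c_*$ bound the characteristic speeds of these states. All estimates in this section are made on $|x_1|\le R_0+c_*T_*+1$, where $t|s|\le C$.

Let $\cB$ be the algebra of $\eps$-dependent smooth functions with $|Z^\beta f|\le C_\beta$ for all $\beta$. In $L_k$ put $\vartheta=a/h\in(0,1)$. Then
\begin{gather*}
Z_1a=a,\qquad Z_1b=-b,\qquad Z_0a=-\ell(1-\vartheta)a,\qquad Z_0b=-\ell\vartheta b,\\
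Z_1\vartheta=2\vartheta(1-\vartheta),\qquad Z_0\vartheta=\ell(2\vartheta-1)\vartheta(1-\vartheta).
\end{gather*}
So $a_s=\vartheta$ and $b_s=1-\vartheta$ belong to $\cB$. Any fixed smooth function of $(t,a,b,y)$ belongs to $\cB$, and to $h\cB$ if it vanishes at $a=b=0$. In $O$, $h$ is comparable to $\langle s\rangle$. It follows that, everywhere,
\begin{equation}\label{wt}
Z_l\ln h,\quad th,\quad\langle s\rangle h^{-1}\sqrt{\nu/t}\ \in\cB,\qquad[Z_0,Z_1]=(Z_0\ln h)Z_1.
\end{equation}
The other commutators of the $Z_l$ vanish.

The reason for the choice \eqref{hyp} is the vector field
\[
D=Z_0+g\p_s,\qquad g=g_k=-\iota^+a-\iota^-b.
\]
It satisfies $Da=-\iota^+a$ and $Db=-\iota^-b$. Hence $D$ and $h_k\p_s$ have constant coefficients in the coordinates $(\ln t,\ln a)$, and
\begin{equation}\label{D}
[D,h_k\p_s]=0,\qquad D\cR f=\cR D_0f\quad\text{in }L_k.
\end{equation}

\begin{lemma}\label{base}
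(1) $\bar J\ge c$ and $|\bar U-U^r|\le C\sqrt{\nu/t}$. The functions $\bar V$, $\bar q$, $\bar J$, $\bar\Psi_t/\langle s\rangle$ and $t\nabla_{t,x}\bar U$ belong to $\cB$.

(2) The error $E=\bar R^{-1}t\cE(\bar U)$ is supported in $\bigcup_k\{|s-k|\le2r\}$. In $O$ it belongs to $\frac\nu t\cB$. In $L_k$,
\[
E\in\frac{\nu}{th}\cB,\qquad E_{i(k)}\in\frac\nu t\cB.
\]

(3) $\Lambda_j-\Lambda_j^0\in th\cB$ in $O$, and $\Lambda_{i(k)}-g_k\in th\cB$ in $L_k$. If $j\ne i(k)$, then $(j-i(k))\Lambda_j\ge c$ for $|s-k|\le2r$.
\end{lemma}

\begin{proof}
For piecewise smooth $f$ and bounded $s$, both $\cR f$ and $\p_s\cR f$ belong to $\cB$. Near the $k$th front, $|\cR f-f|\le C\min(a,-b)\le C\sqrt\omega$, and $\cR f-f\in\omega\cB$ for $|z|\ge r/2$. If $\ell=2$, then $V_0$ is independent of $s$ there, and we gain a factor $t$ for $f=V$. Thus $|\bar V-V|\le C\sqrt{\nu/t}$, $|\bar\Psi-\Psi|\le Ct\sqrt\nu$, and
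\begin{equation}\label{out}
\bar V-V\in\tfrac\nu t\cB,\qquad\bar\Psi-\Psi\in\nu\cB\qquad\text{in }O.
\end{equation}
In $L_k$ we have $\bar J=\vartheta J(k+a)+(1-\vartheta)J(k+b)$. For $s\notin[0,K+1]$, $\bar V$ and $\bar\Psi$ are fixed smooth functions of $(t,ts,y)$. These facts and $|\p_1U^r|\le C/t$ give (1). Together with \eqref{chg} and $\nu/t\le t$, they give the claims of (2) and (3) in $O$.

For $|z|\le2r$, $\bar J\Lambda_j$ differs by $O(r)+o(1)$ from the value of $\lambda_j-\lambda_{i(k)}$ on the front. This gives the last claim of (3) if $r$ is small.

We now work in $L_k$, write $i=i(k)$, and take $z$ as the argument of functions. The vector
\[
Y=\big(V,\ \nabla_yV,\ \nabla_y\Psi,\ t^{-1}D_0V,\ t^{-1}D_0\Psi\big)
\]
is piecewise smooth, since $\Psi_s=O(t)$, and $V_s=O(t)$ where $\iota^\pm=1$. By \eqref{D}, the same vector formed with $\bar V,\bar\Psi,D$ is $\bar Y=Y(a)+Y(b)-Y(0)$. Consider the following smooth functions of $Y$:
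\begin{gather*}
\mathsf T=t^{-1}D_0V+\sum_{j\ge2}A_j(V)\p_{y_j}V,\\
\mathsf M=A(V,\nabla_y\Psi)-t^{-1}D_0\Psi,\qquad\Gamma=\lambda_i(V,\nabla_y\Psi)-t^{-1}D_0\Psi.
\end{gather*}
Let $\Pi(Y)$ be the spectral projection of $A$ for $\lambda_i$, so that $\Pi\mathsf M=\Gamma\Pi$. The right side of \eqref{chg} is unchanged when a multiple of $\p_s$ is added to $\p_t$. Hence $\Psi_s\mathsf T(Y)+\mathsf M(Y)V_s=0$, and
\[
\bar J\,t\cE(\bar U)=\frac ahH^+-\frac bhH^-,
\]
where
\[
H^+=\Psi_s(a)\mathsf T(\bar Y)+\mathsf M(\bar Y)V_s(a),\qquad H^-=\Psi_s(b)\mathsf T(\bar Y)+\mathsf M(\bar Y)V_s(b).
\]
Regard $H^\pm$ as smooth functions of the independent variables $t\ge0$, $a\ge0$, $b\le0$ and $y$. They do not depend on $\eps$ and are divisible by $t^{\ell-1}$. Also $H^+=0$ at $b=0$, and $H^-=0$ at $a=0$. So $H^+=t^{\ell-1}b\hat H^+$ and $H^-=t^{\ell-1}a\hat H^-$ with smooth $\hat H^\pm$. By \eqref{hyp},
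\[
\bar J\,t\cE(\bar U)=\frac{\nu}{th}(\hat H^--\hat H^+).
\]

Lemma \ref{coord}(3) says that $\Gamma(Y)=O(z^2)$. The identity $\Psi_s\Pi\mathsf T+\Gamma\Pi V_s=0$ then shows that $(\Pi\mathsf T)(Y)=O(z^2)$ for each $t>0$. Therefore $\Gamma(\bar Y)$ and $(\Pi\mathsf T)(\bar Y)$ vanish at $a=b=0$ together with their first derivatives in $a$ and $b$. So does $\Pi(\bar Y)H^\pm$. Thus $\Pi(\bar Y)\hat H^\pm$ vanishes at $a=b=0$ and belongs to $h\cB$. This proves (2).

Finally, $\Lambda_i-g=\Gamma(\bar Y)/\bar J$. At $t=0$ the arguments of $\Gamma$ are $V_0$, $\nabla\phi$ and $\sigma-\iota^\pm z$. They are independent of $z$ on a side which is not a fan, while $\Gamma=0$ on a fan by \eqref{fan}. So $\Gamma(\bar Y)$ vanishes both at $t=0$ and at $a=b=0$. It therefore belongs to $th\cB$.
\end{proof}

In the new coordinates $\p_{x_1}=(th\bar J)^{-1}Z_1$ and $\p_{x_j}=Z_j-\bar q_j\p_{x_1}$. The time derivative at fixed $x$ is $t^{-1}Z_0-\bar\Psi_t\p_{x_1}$. Writing $\cB Z$ for combinations of the $Z_l$ with coefficients in $\cB$, we obtain from \eqref{wt}
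\begin{equation}\label{der}
\nabla_x\in(th)^{-1}\cB Z,\qquad\nabla_{t,x}\in(\nu t)^{-1/2}\cB Z.
\end{equation}

\subsection{Hyperbolic Waves}

The linearization of the Euler operator at $U$ is
\[
\cL_UW=W_t+\sum A_j(U)\p_jW+\sum(W\cdot\nabla_U)A_j(U)\,\p_jU.
\]
A hyperbolic wave is a solution of $t\cL_{\bar U}W=F$ which vanishes for $t\le\delta/2$. With $\Lambda=\operatorname{diag}(\Lambda_{-1},\Lambda_0I,\Lambda_1)$, we have
\begin{equation}\label{P}
Pw:=\bar R^{-1}t\cL_{\bar U}(\bar Rw)=Z_0w+\Lambda w_s+t\sum_{j\ge2}\bar R^\top SA_j\bar R\,Z_jw+\mathsf Cw,
\end{equation}
where $\mathsf C=\bar R^{-1}t\cL_{\bar U}\bar R$.

If $[k,k+1]$ is a fan of type $i$, set
\[
\xi_i=\cR\big(\min(\max(s,k),k+1)\big),\qquad N_i=\{k-3r\le s\le k+1+3r\}.
\]
Then $k\le\xi_i\le k+1$, with $\xi_i=k+a$ in $L_k$ and $\xi_i=k+1+b$ in $L_{k+1}$. Outside $N_i$ it is locally constant. If there is no fan of type $i$, put $\xi_i=0$ and $N_i=\emptyset$. The weight
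\[
\Theta=\exp\big(N(\xi_1-\xi_{-1})\big)
\]
plays the role of $\bar\rho^N$ in \cite[Lemma 2.3]{LWW1}. For fixed $N$ it satisfies $c\le\Theta\le C$ and $|\nabla_{t,x}\Theta|\le C/t$. Define the quadratic form $\mathcal K_U$ by
\begin{equation}\label{K}
\p_t(\Theta SW\cdot W)+\sum\p_j(\Theta SA_jW\cdot W)=2\Theta SW\cdot\cL_UW+\mathcal K_U(W),
\end{equation}
where $S$ and $A_j$ are evaluated at $U$. It contains no derivatives of $W$, and it is linear in the first derivatives of $(U,\Theta)$. Below, $\equiv$ means equality modulo $t\cB$, and $\mathbf e_i$ is the coordinate vector with $\bar R\mathbf e_i=\mathbf r_i$.

\begin{lemma}\label{energy}
We have $\mathsf C\in\cB$, and $\mathsf C\mathbf e_i\equiv(\p_s\xi_i)\mathbf e_i$ in $N_i$. For bounded $s$, $Z_0\Lambda\in t^{1/2}\cB$. If $N$ is a sufficiently large constant, then $\mathcal K_{\bar U}(W)\le C|W|^2$.
\end{lemma}

\begin{proof}
For bounded $s$ we have $\bar q\equiv\nabla\phi$, $\bar q_s\equiv0$, $\bar J\equiv\sigma_s$ and $\bar\Psi_t\equiv\sigma$. Outside $N_1\cup N_{-1}$, the function $V_0$ is locally independent of $s$. There $\nabla_{t,x}(\bar U,\bar q)\in\cB$ and $\Theta$ is locally constant, and the claims follow.

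In $N_i$ write $\xi=\xi_i$. A prime denotes the derivative in $s$ taken inside the fan. We have $\cR V_0=V_0(\xi)$ in the two layers, and these functions differ by an element of $\frac\nu t\cB$ in the rest of $N_i$. Hence
\begin{equation}\label{lead}
\bar V\equiv V_0(\xi),\qquad\bar V_s\equiv V_0'(\xi)\xi_s,\qquad Z_0\xi+\Lambda_i\xi_s\equiv0.
\end{equation}
In the layers the last relation follows from $D\xi=0$ and Lemma \ref{base}(3). In $O$ it holds because $Z_0\xi\equiv0$, while $\Lambda_i^0=0$ in the fan and $\xi_s\equiv0$ outside it. Moreover $\xi_s\ge-Ct$, $\sigma_s(\xi)=\sigma_s(s)$, and $Z_0\xi\in\sqrt{\nu/t}\,\cB\subset t^{1/2}\cB$. This proves the claim on $Z_0\Lambda$. It also shows that $\mathsf C\in\xi_s\cB+t\cB$.

Evaluate $A,\lambda_i,\mathbf r_i$ at $(V_0(\xi),\nabla\phi)$. Since $V_0'\parallel\mathbf r_i$, we have $(\mathbf r_i\cdot\nabla_U)A\,V_0'=A'\mathbf r_i$. By \eqref{lead} and \eqref{fan},
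\[
\bar R\,\mathsf C\mathbf e_i\equiv\frac{\xi_s}{\sigma_s}\big[(A-\lambda_i)\mathbf r_i'+A'\mathbf r_i\big]=\frac{\xi_s}{\sigma_s}\lambda_i'\,\mathbf r_i=\xi_s\mathbf r_i.
\]

The divergence of a space-time field $(f^0,\dots,f^d)$, multiplied by $\bar\Psi_s$, equals
\[
\p_t(\bar\Psi_sf^0)+\p_s\Big(f^1-\sum_{j\ge2}\bar q_jf^j-\bar\Psi_tf^0\Big)+\sum_{j\ge2}\p_{y_j}(\bar\Psi_sf^j).
\]
Applying this to \eqref{K} with $W=\bar Rw$ gives
\[
\frac t\Theta\mathcal K_{\bar U}(W)=\sum_j\Big[(Z_0+\Lambda_j\p_s)\ln\Theta+\frac{\p_s\lambda_j(\bar V,\bar q)}{\bar J}\Big]|w_j|^2-2w\cdot\mathsf Cw+O(t)|w|^2.
\]
Here $(Z_0+\Lambda_j\p_s)\ln\Theta\equiv Ni(\Lambda_j-\Lambda_i)\xi_s$. Since $\lambda_i$ is an extreme eigenvalue, $i(\Lambda_j-\Lambda_i)\le-c$ for $j\ne i$. Also $\bar J^{-1}\p_s\lambda_i\equiv\xi_s$. If $w^\perp$ collects the components other than $w_i$, the right side is at most
\[
\max(\xi_s,0)\big[-|w_i|^2+C|w|\,|w^\perp|-cN|w^\perp|^2\big]+C_Nt|w|^2,
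\]
with $C$ and $c$ independent of $N$. The bracket is nonpositive for large $N$.
\end{proof}

We fix this $N$ and introduce three further classes. Call a function \emph{admissible} if it vanishes for $t\le\delta/2$ and for $|x_1|\ge R_0+c_*t$. Let $\cB^*$ and $\cH$ consist of the admissible smooth functions for which, for all $\beta$ and all $\eta>0$,
\[
\sup|Z^\beta f|\le C_{\beta,\eta}\eps^{-\eta}\qquad\text{and}\qquad\sup_t\|Z^\beta f(t)\|_{L^2(\Omega)}\le C_{\beta,\eta}\eps^{-\eta},
\]
respectively. Set
\[
\cF=\frac\nu{th}\cB^*+\nu^{3/4}\cH.
\]
This class is preserved by each $Z_l$ and by multiplication by elements of $\cB$ or $\cB^*$.

The measure $dx$ is comparable to $t\,ds\,dy$, and $th\ge c\sqrt{\nu t}$. The inequality $\sup_s|f|^2\le2\int|f||f_s|\,ds$ and the Sobolev inequality in $y$ give $\cH\subset(\nu t)^{-1/4}\cB^*$. Consequently
\begin{equation}\label{emb}
\cF\subset\sqrt{\nu/t}\;\cB^*\subset\cB^*\cap h\cB^*.
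\end{equation}
Since $\nu\delta^{-1/2}=\gamma\nu^{3/4}$, we also have
\begin{equation}\label{small}
\frac{\nu}{t\langle s\rangle}\cB^*\subset\gamma\nu^{3/4}\cH.
\end{equation}

\begin{lemma}\label{conormal}
If $f\in\cH$, then $Pw=f$ has a solution $w\in\cH$.
\end{lemma}

\begin{proof}
For each $\eps$ this is a linear symmetric hyperbolic system with smooth coefficients. Its solution with zero initial data is smooth, and it is admissible by finite speed of propagation. Let $\|\cdot\|_\Theta$ be the norm of $L^2(\Theta\,dx)$. By \eqref{K} and Lemma \ref{energy}, every admissible $v$ satisfies
\begin{equation}\label{L2}
t\frac d{dt}\|v\|_\Theta^2\le2\langle v,Pv\rangle_\Theta+Ct\|v\|_\Theta^2.
\end{equation}

\emph{Step 1: commutators.} Let $G_{jk}=g_k$ if $j=i(k)$, and $G_{jk}=\Lambda_j$ otherwise. Put
\[
G_j=\sum_k\chi_kG_{jk}+\Big(1-\sum_k\chi_k\Big)\Lambda_j^0,\qquad G=\operatorname{diag}(G_{-1},G_0I,G_1).
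\]
For $0\le\pm z\le2r$ we have $\Lambda^0_{i(k)}=-\iota^\pm z$. This equals $g_k$ if $\ell=2$. If $\ell=1$, it differs from $g_k$ in $O$ by an element of $\frac\nu t\cB$. Thus Lemma \ref{base}(3) gives $\Lambda-G\in th\cB$, and so
\begin{equation}\label{model}
P-(Z_0+G\p_s)\in t\cB Z+\cB.
\end{equation}
We claim that there are $M_{lj}\in\cB$ with
\begin{equation}\label{comm}
[Z_l,Z_0+G_j\p_s]-M_{lj}G_j\p_s\in t^{1/2}\cB Z,\qquad M_{0j}\le Ct^{1/2}.
\end{equation}
The commutator is $(Z_lG_j)\p_s$ for $l\ne1$, and $(Z_1G_j-Z_0h-G_jh_s)\p_s$ for $l=1$. By a fixed partition of unity in $s$, it suffices to consider three regions.

(a) In a layer $L_k$ with $i(k)=j$, we have $Z_0+G_j\p_s=D$, which commutes with $Z_1,\dots,Z_d$. The function $g_k$ is one of $-z$, $-b$, $-a$. Accordingly $Z_0g_k=M_{0j}g_k$, with $M_{0j}$ equal to $0$, $-\vartheta$ or $-(1-\vartheta)$. In each case $M_{0j}\le0$.

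(b) In the part of $O$ inside a fan of type $j$, both $G_j$ and $Z_0h$ belong to $\frac\nu t\cB\subset t\cB$. We take $M_{lj}=0$.

(c) In the rest of $O$ and in the other layers, $|G_j|\ge c\langle s\rangle$. Indeed, $\lambda_j(V_0,\nabla\phi)-\sigma$ is strictly decreasing outside the fans, and it equals $\lambda_j-\lambda_i$ on the fronts and the fan of type $i$. So $\Lambda_j^0$ is positive to the left of the wave of type $j$ and negative to its right. By Lemma \ref{base}(3), $G_j$ is a convex combination of terms of one sign, each of size at least $c\langle s\rangle$. We may therefore divide the commutator by $G_j$. Lemma \ref{energy} gives $M_{0j}=Z_0G_j/G_j\in t^{1/2}\cB$.

This proves \eqref{comm}. Let $M_l=\operatorname{diag}(M_{lj})$, and use \eqref{model} to express $G\p_s$ through $P$ and $Z_0$. We obtain
\[
PZ_l-(Z_l-M_l)P-M_lZ_0\in t^{1/2}\cB Z+\cB.
\]
By induction and \eqref{wt},
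\begin{equation}\label{high}
\begin{split}
PZ^\beta w={}&\beta_0M_0Z^\beta w+\sum_{\beta'\prec\beta}\cB\,Z^{\beta'}w\\
&+t^{1/2}\sum_{|\beta'|=|\beta|}\cB\,Z^{\beta'}w+\sum_{|\beta'|\le|\beta|}\cB\,Z^{\beta'}f.
\end{split}
\end{equation}
Here $\cB$ stands for a coefficient in that class. The relation $\beta'\prec\beta$ means that either $|\beta'|<|\beta|$, or $|\beta'|=|\beta|$ and $\beta_0'>\beta_0$.

\emph{Step 2: summation.} Fix an order $n$ and let $\pi(\beta)=(n+1)|\beta|-\beta_0$. If $|\beta|\le n$ and $\beta'\prec\beta$, then $\pi(\beta')\le\pi(\beta)-1$. For $0<\varsigma<1$ put
\[
I=\sum_{|\beta|\le n}\varsigma^{2\pi(\beta)}\|Z^\beta w\|_\Theta^2.
\]
From \eqref{L2}, \eqref{high} and $M_0\le Ct^{1/2}$,
\[
tI'\le(C_n\varsigma+C_{n,\varsigma}t^{1/2})I+C_{n,\varsigma}I^{1/2}\sum_{|\beta|\le n}\|Z^\beta f\|_\Theta.
\]
The function $t^{1/2}$ is integrable with respect to $dt/t$. Gronwall's inequality therefore gives
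\[
\sup_tI^{1/2}\le C_{n,\varsigma}\,\delta^{-C_n\varsigma}|\ln\delta|\,\sup_t\sum_{|\beta|\le n}\|Z^\beta f\|_\Theta.
\]
Since $C_n$ does not depend on $\varsigma$, and $\varsigma$ is arbitrary, $w\in\cH$.
\end{proof}

At an edge of a fan, $\nu/(th)$ has $L^2$ norm of order $\nu^{3/4}t^{-1/4}$. So Lemma \ref{conormal} alone does not suffice for sources in $\cF$.

\begin{lemma}\label{solve}
(1) If $F\in\cF$, then $t\cL_{\bar U}W=F$ has a solution $W\in\cF$.

(2) Let $\zeta$ be a fixed smooth function of $t/\delta$, equal to $0$ for $t\le\delta/2$ and to $1$ for $t\ge\delta$. Then $t\cL_{\bar U}W=\zeta\,t\cE(\bar U)$ has a solution $W\in\gamma\cF$.
\end{lemma}

\begin{proof}
Let $\hat\chi_k(s)$ be a cutoff supported in $|s-k|<r$ and equal to $1$ for $|s-k|\le r/2$. Given $f\in\frac\nu{th}\cB^*$, define $w^k$ by
\[
w^k_{i(k)}=0,\qquad w^k_j=\hat\chi_k\int_k^s\Lambda_j^{-1}f_j\,ds'\quad(j\ne i(k)).
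\]
Then $w^k\in\frac\nu t\cB^*$. Indeed, $\int_{L_k}h^{-1}ds\le C|\ln\eps|$, the fields $Z_0,Z_2,\dots,Z_d$ commute with the integral, and $Z_1$ turns the integral into $h\Lambda_j^{-1}f_j$. By \eqref{P} and \eqref{small},
\begin{equation}\label{trans}
w^k,\quad Pw^k-\hat\chi_kf^\perp\ \in\gamma\nu^{3/4}\cH,
\end{equation}
where $f^\perp$ is $f$ with the block $i(k)$ replaced by zero.

For (2) take $f=\zeta E$. By Lemma \ref{base}(2), \eqref{small} and \eqref{trans}, $f-\sum_kPw^k\in\gamma\nu^{3/4}\cH$. Lemma \ref{conormal} applies to this remainder.

For (1), Lemma \ref{conormal} reduces the problem to $f=\bar R^{-1}F\in\frac\nu{th}\cB^*$, and to solving $Pw=f$ in $\cF$ modulo $\nu^{3/4}\cH$. By \eqref{small} and \eqref{trans}, only the terms $\hat\chi_kf_{i(k)}$ remain. If $\ell=2$, such a term already belongs to $\nu^{3/4}\cH$, because $\int_{L_k}h^{-2}ds\le Ct\nu^{-1/2}$.

If $\ell=1$, put $i=i(k)$ and solve
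\[
Dv=\hat\chi_k\,th_kf_i\quad(s\in\R),\qquad v=0\quad\text{for }t\le\delta/2.
\]
The fields $D,h_k\p_s,Z_2,\dots,Z_d$ commute. In $L_k$ they generate the same $\cB$-module as the $Z_l$, since $g/h\in\cB$. We integrate along $D$ over an interval of $\ln t$ of length $O(|\ln\eps|)$ and obtain $v\in\nu\cB^*$ in $L_k$.

Next, $D(th)=th\,\p_s\xi_i$ in $L_k$: both sides equal $ta$ at a left edge and $-tb$ at a right edge. So $v^*=v/(th)$ satisfies $Dv^*+(\p_s\xi_i)v^*=\hat\chi_kf_i$. Let $w=\hat\chi_kv^*\mathbf e_i\in\frac\nu{th}\cB^*$. By \eqref{P} and Lemmas \ref{base}(3) and \ref{energy},
\[
Pw-\hat\chi_kf_i\mathbf e_i\in\frac\nu h\cB^*+\frac\nu t\cB^*,
\]
with support in $L_k$; the second term comes from the cutoff. This error belongs to $\nu^{3/4}\cH$, by \eqref{small} and $\int_{L_k}h^{-2}ds\le C\sqrt{t/\nu}$.
\end{proof}

\subsection{Approximate Solution Profile}

Each new hyperbolic wave improves the accuracy by a factor $\gamma$.

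\begin{lemma}\label{profile}
For every $n\ge1$ there are hyperbolic waves $W_k\in\gamma^k\cF$ such that $\tilde U=\bar U+W_1+\dots+W_n$ satisfies, for $\delta\le t\le T_*$ and all $k\ge0$,
\begin{gather}
|\tilde U-U^r|\le C\sqrt{\nu/t},\qquad|\tilde U-\bar U|+t|\nabla_{t,x}(\tilde U-\bar U)|\le C\gamma^{1/2},\label{pr1}\\
|\nabla_x^{k+1}\tilde U|\le C_kt^{-1}(\eps t)^{-k/2},\qquad|(\eps\nabla_x)^k\,t\cN(\tilde U)|\le C_k\gamma^{n+1/2}.\label{pr2}
\end{gather}
For $|x_1|\ge R_0+c_*T_*$, $\tilde U$ equals the far field states.
\end{lemma}

\begin{proof}
Let $\mathcal M(W)=t\cN(\bar U+W)-t\cN(\bar U)-t\cL_{\bar U}W$. We first show that, for $k\ge1$,
\begin{equation}\label{gain}
W\in\gamma\cF,\quad W'\in\gamma^k\cF\quad\Longrightarrow\quad\mathcal M(W+W')-\mathcal M(W)\in\gamma^{k+1}\cF.
\end{equation}
The difference is the average of
\[
t(\cL_U-\cL_{\bar U})W'-\eps t\,\mathcal V'(U)W'
\]
over $U$ on the segment from $\bar U+W$ to $\bar U+W+W'$. By \eqref{emb} and \eqref{der},
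\[
U-\bar U\in\gamma(\cB^*\cap h\cB^*),\qquad t\nabla_x(U-\bar U)\in\gamma\cB^*,\qquad t\nabla_xW'\in h^{-1}\gamma^k\cF.
\]
So the first term belongs to $\gamma^{k+1}\cF$. Since $\gamma$ is a positive power of $\eps$, we have $U\in\cB$. Each term of $\mathcal V'(U)W'$ is linear in $W'$ and contains two space derivatives in total. By \eqref{der}, the second term belongs to $(\eps/\nu)\gamma^k\cF=\gamma^{k+1}\cF$. This proves \eqref{gain}.

Since $t\nabla_x\bar U\in\cB$, we have $\eps t\mathcal V(\bar U)\in\frac{\eps}{th}\cB=\gamma\frac\nu{th}\cB$. The two parts of Lemma \ref{solve} give $W_1\in\gamma\cF$ with
\[
t\cL_{\bar U}W_1=-\zeta\,t\cN(\bar U).
\]
Put $W^{(0)}=0$ and $W^{(k)}=W_1+\dots+W_k$, and solve successively
\[
t\cL_{\bar U}W_{k+1}=\mathcal M(W^{(k-1)})-\mathcal M(W^{(k)}).
\]
By \eqref{gain} and Lemma \ref{solve}(1), $W_k\in\gamma^k\cF$. For $t\ge\delta$ we have $\zeta=1$, and hence
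\[
t\cN(\tilde U)=\mathcal M(W^{(n)})-\mathcal M(W^{(n-1)})\in\gamma^{n+1}\cF\subset\gamma^{n+1/2}\cB.
\]
Also $\tilde U-\bar U\in\gamma^{1/2}\sqrt{\nu/t}\,\cB$ by \eqref{emb}. The estimates now follow from \eqref{der}, Lemma \ref{base}(1) and $\eps\le\nu\le t$.
\end{proof}

From now on $n$ is fixed so that $\gamma^n\le\eps^{d/2+1}$.

\section{Reformulation of the Problem}

We solve \eqref{NS} for $\delta\le t\le T_*$ in the form $U=\tilde U+\Phi$, and translate the time at the end. As in \cite{Xi,LWW1}, we use the scaled variables
\[
\tau=t/\eps\in[\tau_0,\tau_*]=[\delta/\eps,T_*/\eps],\qquad X=x/\eps\in\Omega_\eps=\R\times(\R/\eps^{-1}\mathbb Z)^{d-1}.
\]
In Sections 3 and 4, $\p_j$ and $\nabla$ refer to $X$, $\|\cdot\|_k$ is the norm of $H^k(\Omega_\eps)$, and $\|\cdot\|=\|\cdot\|_0$. Thus $\|\cdot\|_m$ is the norm $\|\cdot\|_{m,\eps}$ of Theorem \ref{thm1}. The constants in the Sobolev and Moser inequalities on $\Omega_\eps$ are uniform for $\eps\le1$.

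Write $\Phi=(\Phi_\rho,\Phi_u,\Phi_\theta)$ and $\Phi'=(\Phi_u,\Phi_\theta)$. The perturbation satisfies
\begin{equation}\label{pert}
\Phi_\tau+\sum A_j(U)\p_j\Phi-\sum B_{jl}(U)\p_j\p_l\Phi=\mathcal G-\mathsf r,\qquad\Phi(\tau_0)=\Phi_0,
\end{equation}
where $\mathsf r=\eps\cN(\tilde U)$ and
\[
\begin{split}
\mathcal G={}&-\sum\big(A_j(U)-A_j(\tilde U)\big)\p_j\tilde U+\sum\big(B_{jl}(U)-B_{jl}(\tilde U)\big)\p_j\p_l\tilde U\\
&+Q(U,\nabla u)-Q(\tilde U,\nabla\tilde u).
\end{split}
\]
The support of $\mathsf r(\tau)$ has measure $O(\eps^{-d})$. So \eqref{pr2} gives
\begin{equation}\label{sc}
|\nabla^k\tilde U|\le C_k\tau^{-(k+1)/2}\quad(k\ge1),\qquad
\int_{\tau_0}^{\tau_*}\|\mathsf r\|_m\,d\tau\le C\eps^{-d/2}\gamma^{n+1/2}|\ln\delta|\le C\eps.
\end{equation}
Put $\cD^2=\|\nabla\Phi\|_{m-1}^2+\|\nabla\Phi'\|_m^2$. Solutions are taken in the class $\Phi\in C_\tau H^m$, $\nabla\Phi'\in L^2_\tau H^m$.

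\begin{proposition}\label{exist}
There are $c_0,\eps_0>0$ such that, if $\eps<\eps_0$ and $\|\Phi_0\|_m\le c_0$, then \eqref{pert} has a unique solution on $[\tau_0,\tau_*]$, and
\begin{equation}\label{est}
\sup_\tau\|\Phi\|_m^2+\int\cD^2\,d\tau\le C\big(\|\Phi_0\|_m+\eps\big)^2.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\delta\le T_*-T$. In the original variables set $U_0^\eps=\tilde U(\delta)$ and $U^\eps(t)=(\tilde U+\Phi)(t+\delta)$. Then
\[
U^\eps(t)-U^r(t)=\Phi(t+\delta)+(\tilde U-U^r)(t+\delta)+\big(U^r(t+\delta)-U^r(t)\big).
\]
By \eqref{est}, the first term is $O(\|\Phi_0\|_{m,\eps}+\eps)$ in $L^\infty(\Omega)$ and $O(\eps^{d/2})$ in $L^2(\Omega)$. The second has uniformly bounded support. By \eqref{pr1} and $\nu\le\delta^2$, it is at most $C\delta(t+\delta)^{-1/2}$.

By Definition \ref{def}, $\p_tU^r$ is $O(1/t)$ in the fans, which have width $O(t)$. Elsewhere it is bounded, and it has compact support. Hence the third term is $O(\min(1,\delta/t))$ in $L^\infty$ and $O(\delta^{1/2})$ in $L^2$. This proves \eqref{rate} and \eqref{rate2}.

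If $\Phi_0=0$, then $|\nabla_x\Phi|\le C\eps^{-1}\|\Phi\|_m\le C$. The gradient bound follows from \eqref{pr2}.
\end{proof}

The local theory for symmetric hyperbolic-parabolic systems \cite{VH,Ka} applies to \eqref{pert}. For $H^m$ data with $\rho$ and $\theta$ bounded away from zero, it gives a unique solution in the above class. The lifespan is bounded below in terms of these lower bounds and the $H^m$ norm. By the usual continuation argument, Proposition \ref{exist} is therefore a consequence of the following statement.

\begin{proposition}[a priori estimates]\label{apriori}
There are $c_1,C>0$ such that the following holds for small $\eps$. If $\Phi$ solves \eqref{pert} on $[\tau_0,\tau_1]\subset[\tau_0,\tau_*]$ and $\|\Phi\|_m\le c_1$ there, then \eqref{est} holds on $[\tau_0,\tau_1]$.
\end{proposition}

\section{A Priori Estimates}

This section proves Proposition \ref{apriori}. We take $c_1$ so small that $U$ stays in a fixed compact set of states, and $\eps$ so small that $1/\tau_0\le c_1$. The constants below do not depend on $c_1$. All error terms will be bounded by
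\[
\mathcal X=c_1\cD^2+\tau^{-1}\|\Phi\|\cD+\mathsf b(\tau)\|\Phi\|^2+\|\Phi\|_m\|\mathsf r\|_m,\qquad\mathsf b=\eps+\gamma^{1/2}\tau^{-1}+\tau^{-3/2}.
\]
Note that $\int_{\tau_0}^{\tau_*}\mathsf b\,d\tau\le C$ and $\eps\le T_*/\tau$.

\begin{lemma}\label{l1}
For $I_0=\int\Theta S(\tilde U)\Phi\cdot\Phi\,dX$ we have $\frac{d}{d\tau}I_0+c\|\nabla\Phi'\|^2\le C\mathcal X$.
\end{lemma}

\begin{proof}
In the original variables, Lemma \ref{energy}, \eqref{pr1} and $|\nabla_{t,x}(\bar U,\Theta)|\le C/t$ give
\[
\mathcal K_{\tilde U}(W)\le C(1+\gamma^{1/2}/t)|W|^2.
\]
After scaling, this form is at most $C\mathsf b|W|^2$. With $\cL$ now taken in the scaled variables, \eqref{pert} reads
\[
\cL_{\tilde U}\Phi-\sum B_{jl}(\tilde U)\p_j\p_l\Phi=\mathcal G_*-\mathsf r.
\]
By Taylor's formula and \eqref{sc},
\[
|\mathcal G_*|\le C\Big(|\Phi|\big(|\nabla\Phi|+|\nabla^2\Phi|\big)+|\nabla\Phi|^2+\tau^{-1}\big(|\Phi|^2+|\nabla\Phi|\big)+\tau^{-3/2}|\Phi|\Big).
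\]
Integrate \eqref{K}, and integrate by parts in the viscous terms, using \eqref{visc} and $\mu+\mu'\ge0$. Derivatives of $\Theta$ and $\tilde\theta$ contribute at most $C\tau^{-1}\|\Phi\|\cD$. Hence
\[
\frac d{d\tau}I_0+c\|\nabla\Phi'\|^2\le C\mathcal X+C\int|\Phi||\mathcal G_*|\,dX.
\]

Rescaling Ladyzhenskaya's inequality from $\R\times\T$, we have on each $(X_1,X_2)$-slice
\[
\|f\|_{L^4}^4\le C\|f\|_{L^2}^2\big(\|\nabla f\|_{L^2}^2+\eps^2\|f\|_{L^2}^2\big).
\]
The $L^2$ norm of $\Phi$ on any slice is at most $C\|\Phi\|_m$. Integration in the remaining variables gives $\|\Phi\|_{L^4}^2\le Cc_1(\cD+\eps\|\Phi\|)$. Therefore
\[
\int|\Phi||\mathcal G_*|\,dX\le C\|\Phi\|_{L^4}^2\big(\cD+\tau^{-1}\|\Phi\|\big)+C\mathcal X\le C\mathcal X.\qedhere
\]
\end{proof}

\begin{lemma}\label{l2}
For $I_1=\sum_{1\le|\beta|\le m}\int S(U)\p^\beta\Phi\cdot\p^\beta\Phi\,dX$ we have
\[
\frac d{d\tau}I_1+c\|\nabla^2\Phi'\|_{m-1}^2\le C\mathcal X.
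\]
\end{lemma}

\begin{proof}
By \eqref{sc} and the Moser inequalities, $\|\mathcal G\|_m\le C(\tau^{-1}\|\Phi\|+c_1\cD)$. Here we use that $Q$ is quadratic in $\nabla u$ and does not involve $\nabla\rho$. For a smooth function $f$, split $f(U)$ into $f(\tilde U)$ and $f(U)-f(\tilde U)$. This gives
\[
\|[\p^\beta,f(U)]v\|\le Cc_1\|v\|_{m-1},\qquad|\beta|\le m.
\]
We apply this with $v=\nabla\Phi$ and $v=\nabla^2\Phi'$. For $|\beta|\le m$ we obtain
\begin{equation}\label{diff}
\begin{gathered}
\Big(\p_\tau+\sum A_j(U)\p_j-\sum B_{jl}(U)\p_j\p_l\Big)\p^\beta\Phi=\mathcal G_\beta,\\
\|\mathcal G_\beta\|\le C\big(c_1\cD+\tau^{-1}\|\Phi\|+\|\mathsf r\|_m\big).
\end{gathered}
\end{equation}
In particular $\|\nabla\Phi\|_{m-1}\|\mathcal G_\beta\|\le C\mathcal X$.

Since $m>\frac d2+2$, the equations for $U$ give $|U_\tau|+|\nabla U|\le Cc_1$. For $|\beta|\ge1$, multiply \eqref{diff} by $S(U)\p^\beta\Phi$ and integrate by parts, using the symmetry of $SA_j$ and \eqref{visc}. The terms with a derivative on a coefficient are bounded by $Cc_1\cD^2$, and the lemma follows. At top order the computation is justified by Friedrichs mollifiers.
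\end{proof}

The dissipation of the density comes from the classical cross term of \cite{MN,Ka}.

\begin{lemma}\label{l3}
For $I_2=\sum_{|\beta|\le m-1}\int\p^\beta\Phi_u\cdot\nabla\p^\beta\Phi_\rho\,dX$ we have
\[
\frac d{d\tau}I_2+c\|\nabla\Phi_\rho\|_{m-1}^2\le C\|\nabla\Phi'\|_m\cD+C\mathcal X.
\]
\end{lemma}

\begin{proof}
For $|\beta|\le m-1$, the density and velocity components of \eqref{diff} give
\begin{gather*}
\|\p_\tau\p^\beta\Phi_\rho\|\le C\cD+\|\mathcal G_\beta\|,\\
\big\|\p_\tau\p^\beta\Phi_u+\rho^{-1}p_\rho\nabla\p^\beta\Phi_\rho\big\|\le C\|\nabla\Phi'\|_m+\|\mathcal G_\beta\|.
\end{gather*}
Insert these bounds in
\[
\frac d{d\tau}I_2=\sum_\beta\int\big(\p_\tau\p^\beta\Phi_u\cdot\nabla\p^\beta\Phi_\rho-\dv\p^\beta\Phi_u\;\p_\tau\p^\beta\Phi_\rho\big)\,dX
\]
and use $p_\rho/\rho\ge c$.
\end{proof}

For a small constant $c_2$, the sum $I=I_0+I_1+c_2I_2$ is comparable to $\|\Phi\|_m^2$. By the three lemmas and Young's inequality, it satisfies $\frac d{d\tau}I+c\cD^2\le C\mathcal X$. Now choose $c_1$ small, and apply Young's inequality to $\tau^{-1}\|\Phi\|\cD$. We arrive at
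\[
\frac d{d\tau}I+c\cD^2\le C\mathsf bI+CI^{1/2}\|\mathsf r\|_m.
\]
Gronwall's inequality and \eqref{sc} give \eqref{est}. This proves Proposition \ref{apriori}, and with it Theorem \ref{thm1}.

\section{Optimality of the Exponent}

We prove Theorem \ref{thm2}, in the original variables. Write \eqref{NS} as
\[
\p_tF_0(U)+\sum\p_jF_j(U)=\eps\sum\p_j\big(\mathsf B_{jl}(U)\p_lU\big).
\]
Then $F_j'=F_0'A_j$, and $\sum n_jn_l\mathsf B_{jl}=F_0'\sum n_jn_lB_{jl}$ for every $\mathbf n$.

Let $x_1=\varphi(t,y)$ be an edge of a fan of type $i$. Let $U_*(t,y)$ be the trace of $U^r$ on it, and put $\mathbf n=(1,-\nabla_y\varphi)$ and $\mathbf r=\mathbf r_i(U_*,\nabla_y\varphi)$. Set
\[
\mathbf l=F_0'(U_*)^{-\top}S(U_*)\mathbf r,\qquad F_{\mathbf n}=\sum n_jF_j-\varphi_tF_0.
\]
By the symmetry of $SA$ and by \eqref{visc},
\begin{equation}\label{pos}
\mathbf l^\top F_{\mathbf n}'(U_*)=0,\qquad b_*:=\mathbf l\cdot\sum n_jn_l\mathsf B_{jl}(U_*)\mathbf r>0.
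\end{equation}
The continuity of $U^r$ and the Euler equations show that the jump of the gradient across the edge is $[\p_lU^r]=a_*n_l\mathbf r$, with a scalar $a_*(t,y)$. On the fan side $|\p_1U^r|\ge c/t$ for small $t$, and on the other side it is bounded. So $a_*\ne0$ for $t\le2t_0$ if $t_0$ is small.

Suppose that the theorem fails. Then there are solutions, along a sequence $\eps\to0$, with $\varpi:=\sup|U^\eps-U^r|=o(\eps^{1/2})$. They satisfy the entropy identity
\[
(\rho\mathsf s)_t+\dv(\rho\mathsf su)=\eps\kappa\Delta\ln\theta+\eps\big(\theta^{-1}\mathbb S:\nabla u+\kappa\theta^{-2}|\nabla\theta|^2\big).
\]
The Lipschitz solution $U^r$ satisfies it with $\eps=0$. Subtract, and test with $\zeta^2$ for a fixed $\zeta\in C_c^\infty((t_0,2t_0)\times\Omega)$. This gives $\eps\iint\zeta^2\,\mathbb S:\nabla u^\eps\le C(\varpi+\eps)$.

Let $\mathbb D^0$ be the trace-free symmetric gradient. Then $\mathbb S:\nabla u\ge2\mu|\mathbb D^0u|^2$. For compactly supported $v$ and $d\ge2$, integration by parts gives $\int|\mathbb D^0v|^2\ge\frac12\int|\nabla v|^2$. Taking $v=\zeta u^\eps$, we find
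\begin{equation}\label{grad}
\iint\zeta^2|\nabla u^\eps|^2\le C(\varpi/\eps+1)=o(\eps^{-1/2}).
\end{equation}

Choose $0\le f\in C_c^\infty((t_0,2t_0)\times\T^{d-1})$, not identically zero, and $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$. The test function
\[
\Xi=f\,\chi\big((x_1-\varphi)/\sqrt\eps\big)\,\mathbf l
\]
has support of measure $O(\sqrt\eps)$, and we may assume that $\zeta=1$ there. The two systems give
\begin{equation}\label{weak}
\begin{split}
&\iint\Big[\Xi_t\cdot\big(F_0(U^\eps)-F_0(U^r)\big)+\sum\p_j\Xi\cdot\big(F_j(U^\eps)-F_j(U^r)\big)\Big]\\
&\qquad=\eps\iint\sum\p_j\Xi\cdot\mathsf B_{jl}(U^\eps)\p_lU^\eps.
\end{split}
\end{equation}
On the left, the terms with a derivative on $\chi$ add up to $\eps^{-1/2}f\chi'\,\mathbf l\cdot(F_{\mathbf n}(U^\eps)-F_{\mathbf n}(U^r))$. Both states are within $C\sqrt\eps$ of $U_*$, so this is $O(\varpi)$ by \eqref{pos}. The other terms are also $O(\varpi)$. Hence the left side is $O(\varpi\sqrt\eps)=o(\eps)$.

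In the integral on the right, first replace $\mathsf B_{jl}(U^\eps)$ by $\mathsf B_{jl}(U_*)$. Only the flux $\mathbb Su$ has variable coefficients. So the error is at most $C\iint_{\operatorname{supp}\Xi}|\nabla u^\eps|$, which is $o(1)$ by \eqref{grad}. Next replace $U^\eps$ by $U^r$. After an integration by parts, the error is $O(\eps^{-1}\varpi\sqrt\eps)=o(1)$. The remaining integral converges to
\[
-\iint f\,\mathbf l\cdot\sum n_j\mathsf B_{jl}(U_*)[\p_lU^r]\,dy\,dt=-\iint f\,a_*b_*\,dy\,dt\ne0.
\]
Dividing \eqref{weak} by $\eps$ gives a contradiction. This proves Theorem \ref{thm2}.

\end{document}
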